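# Uniqueness and pseudolocality for geometric flows beyond the scale-invariant rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in a geometric flow of order $2m$ with curvature scale at most $a(t)$, disturbances travel at speed $O(a^{2m-1})$, up to Gaussian tails. This gives local estimates and uniqueness whenever $\int_0 a^{2m-1}\,dt<\infty$. Complete Ricci flows are unique if $|\mathrm{Rm}|\le Ct^{-\gamma}$ for some $\gamma<2$; the best previous result was $\gamma=1$. Proper Willmore and surface diffusion flows are unique if $|A|\le Ct^{-\gamma}$ for some $\gamma<1/3$. We also prove a local pseudolocality theorem for complete Ricci flows with no curvature bound. It follows that a noncollapsed Ricci flow obeying our bound is the only smooth complete flow with its initial metric.

## 1. Introduction

Simon and Wheeler [SW], following Simon [Si], proved local estimates and uniqueness for $\partial_tu=-\Delta^2u$ under the scale-invariant bound $|\Delta u|^2\le k_0/t$. We study the corresponding question for nonlinear geometric flows: how fast can the curvature bound blow up as $t\downarrow0$ before information can arrive from infinity? The scale-invariant rate turns out not to be the threshold.

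### Setting

A *flow* is one of the following two objects. Both are smooth on $M^n\times[0,T]$.

**(R)** A Ricci flow $g(t)$ that is complete for every $t$. We set $m=1$ and $\kappa=|\mathrm{Rm}|^{1/2}$.

**(E)** A proper map $F:M\times[0,T]\to\mathbb R^N$ whose time slices are immersions, solving
$$\partial_tF=-(-\Delta)^mF+P.$$
Here $g$ is the induced metric, $\nabla$ acts componentwise on $\mathbb R^N$-valued tensors, $A=\nabla^2F$, and $\kappa=|A|$. The term $P$ is a fixed linear combination of $\mathbb R^N$-valued contractions, by $g^{-1}$ and the Euclidean product, of
$$\nabla^{k_1}F\otimes\dots\otimes\nabla^{k_l}F,\qquad 1\le k_i\le 2m-1,\qquad \sum(k_i-1)=2m-1 .$$

For $m=1$, (E) is mean curvature flow. Normal fields satisfy $\nabla_i^\perp\xi=\nabla_i\xi+g^{jk}\langle\xi,A_{ij}\rangle\nabla_kF$. Hence for $m=2$ the class contains the Willmore, surface diffusion and free elastic flows, as well as $\partial_tF=-\Delta^2F$, in any codimension.

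A continuous nonincreasing function $a:(0,T]\to(0,\infty)$ is *admissible* if
$$\int_0^Ta(t)^{2m-1}\,dt<\infty .$$

### Previous results

*Ricci flow.* Uniqueness with bounded curvature is due to Chen–Zhu [CZ]. Kotschwar [K] gave an energy proof that allows some unbounded curvature. The best general result is Lee's [Le], which assumes $|\mathrm{Rm}|\le C/t$ for both flows.

*Strong uniqueness* means uniqueness among all smooth complete Ricci flows. It is known on surfaces [T2], and for noncollapsed three-manifolds with $\mathrm{Ric}\ge0$ ([Le], extending [C]). Huang and Peng [HP] recently proved it in all dimensions when $\mathrm{Ric}_{g(0)}\ge-K$ and $\operatorname{inj}_{g(0)}\ge i_0>0$.

*Flows of type (E).* For mean curvature flow, Chen–Yin [CY] treat bounded $A$, and Lee–Ma [LM] reach the rate $|A|^2\le C/t$. (They also allow non-proper immersions and curved ambient spaces, which we do not.) For noncompact Willmore and surface diffusion flow, the results I know concern graphs of small slope [KL] or uniformly regular hypersurfaces [LSS].

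### New results

**Theorem A (uniqueness).** *Let two flows solve the same equation with the same initial data. If both satisfy $\kappa\le a(t)$ for an admissible $a$, then they coincide.*

There is no growth, volume or noncollapsing assumption on the initial data. For power laws the theorem reads as follows.

| Flow | Scale-invariant rate | Theorem A |
|---|---|---|
| Ricci | $\lvert\mathrm{Rm}\rvert\le Ct^{-1}$ | $Ct^{-\gamma}$, $\gamma<2$ |
| Mean curvature | $\lvert A\rvert\le Ct^{-1/2}$ | $Ct^{-\gamma}$, $\gamma<1$ |
| Willmore, surface diffusion | $\lvert A\rvert\le Ct^{-1/4}$ | $Ct^{-\gamma}$, $\gamma<1/3$ |

**Theorem B (strong uniqueness).** *Let $g(t)$ be a complete Ricci flow with $|\mathrm{Rm}|\le a(t)^2$ and $\operatorname{inj}_{g(t)}\ge1/a(t)$, where $a$ is admissible. Then every smooth complete Ricci flow starting from $g(0)$ equals $g(t)$ on their common time interval.*

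For example, let $(M,g_0)$ be complete, with the volumes of unit balls bounded below. Suppose that its curvature operator is bounded below, or that $n=3$ and its Ricci curvature is bounded below. The flows constructed in [La, ST2] satisfy $|\mathrm{Rm}|\le C/t$ and $\operatorname{inj}\ge\sqrt{t/C}$. By Theorem B they are the only complete flows from $g_0$.

Both theorems come from local estimates. Fix $o\in M$ and define:

- in case (R), $d(x,t)=d_{g(t)}(o,x)$ and $\Omega_R=\overline B_{g(0)}(o,R)\times[0,T]$;
- in case (E), $d(x,t)=|F(x,t)-F(o,0)|$ and $\Omega_R=\{d\le R\}$.

In both cases $d$ is continuous and proper on $M\times[0,T]$, and it is $1$-Lipschitz for $g(t)$. (In case (R) we take $M$ connected.)

**Theorem C (local estimates).** *There are positive constants $C_0,L_0,\varepsilon,c,C$, depending only on the equation and the dimensions, with the following properties. Let a flow satisfy $\kappa\le a(t)$ on $\Omega_R$ for $t>0$, with $a$ admissible.*

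*(a) If $\kappa\le1/R$ on the time-zero slice of $\Omega_R$, then*
$$\kappa(x,t)\le \frac{C_0}{R-d(x,t)-L_0\int_0^ta^{2m-1}}$$
*wherever the denominator is positive.*

*(b) Let a second flow satisfy $\tilde\kappa\le a(t)$ on $\tilde\Omega_R$ and have the same initial data on $\{d(\cdot,0)\le R\}$. Suppose that*
$$T^{1/2m}+\int_0^Ta^{2m-1}\le\varepsilon R. \tag{1}$$
*Then $|g-\tilde g|_g(o,t)$, and in case (E) also $R^{-1}|F-\tilde F|(o,t)$, is at most*
$$C\exp\big(-c\,(R^{2m}/t)^{1/(2m-1)}\big).$$

Theorem B also needs Perelman's pseudolocality theorem [P, §10] without the bounded curvature assumption of [CTY]. Huang and Peng obtained a version in which the initial geometry is controlled uniformly on all of $M$. Starting from an identity of theirs, we prove a local version. Its only global hypothesis besides completeness is a lower bound on the scalar curvature $\mathrm{Sc}$. At positive times such a bound always holds, since $\mathrm{Sc}\ge-n/(2t)$ by [C, Corollary 2.3].

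**Theorem D (pseudolocality).** *For $n\ge2$ and $\alpha\in(0,1]$ there is $\epsilon>0$ with the following property. Let $g(t)$ be a smooth complete Ricci flow with $\mathrm{Sc}_{g(0)}\ge-r^{-2}$ on $M$. Suppose that at time $0$ every smooth domain $V\subset B_{g(0)}(o,r)$ satisfies $|\partial V|^n\ge(1-\epsilon)c_n|V|^{n-1}$, where $c_n$ is the Euclidean constant. Then*
$$|\mathrm{Rm}|(x,t)\le\alpha/t+(\epsilon r)^{-2}\qquad\text{whenever } 0<t\le(\epsilon r)^2,\ \ d(x,t)\le\epsilon r .$$

Section 8 shows that the exponents $2$ and $1$ in the table are sharp among flows that attain their initial data by local smooth convergence. In those examples the two solutions have different topology for $t>0$. I do not prove that the uniqueness threshold is sharp on a fixed manifold, or for $m\ge2$.

### Method

We measure the difference of two flows at the current curvature scale and *truncate it at $1$*. The truncated difference obeys a local inequality even where the two metrics are not comparable. Over one time step $a^{-2m}$ it grows by a bounded factor, and over one space step $a^{-1}$ its influence decays by a definite factor. So it spreads at speed $a^{2m-1}$. No gauge is fixed.

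Below, constants depend only on the equation and the dimensions unless stated otherwise. We use Shi's local estimates, interior estimates for linear parabolic systems, and Hamilton's compactness theorem without further comment.

## 2. Regularity and distances

A flow is *$\lambda$-regular* on a set if, for $0\le k\le8m$, it satisfies there $|\nabla^k\mathrm{Rm}|\le\lambda^{k+2}$ in case (R), or $|\nabla^kA|\le\lambda^{k+1}$ in case (E).

In case (E) put
$$\mathcal Q_r(x,t)=\{(y,s):|F(y,s)-F(x,t)|\le r,\ t-r^{2m}\le s\le t\}.$$
A piece of the flow that is the graph of a vector-valued function $v$ satisfies
$$\partial_tv+(-1)^mg^{i_1j_1}\cdots g^{i_mj_m}\,\partial_{i_1}\partial_{j_1}\cdots\partial_{i_m}\partial_{j_m}v=\mathcal B. \tag{2}$$
Here $g_{ij}=\delta_{ij}+\partial_iv\cdot\partial_jv$, and $\mathcal B$ is a sum of terms $c(Dv)*D^{k_1}v*\dots*D^{k_l}v$ with $l\ge2$ and $2\le k_i\le2m-1$.

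**Lemma 1.** *In case (E), suppose $r^{2m}\le t$ and $|A|\le1/r$ on $\mathcal Q_r(x,t)$. Then*
$$|\nabla^kA|(x,t)\le C_kr^{-k}\sup_{\mathcal Q_r(x,t)}|A| .$$

*Proof.* Scale so that $r=1$, and let $q=\max_{0\le j\le2m}|\nabla^jA|^{1/(j+1)}$.

Suppose first that $q\le2$ on $\mathcal Q_1(x,t)$. Then $\partial_tF$ and $\nabla\partial_tF$ are bounded. So near $(x,t)$ the flow is a graph over a backward cylinder of fixed size in the tangent plane. The graph function has $|Dv|\le1$, with bounds on $\partial_tv$ and on the spatial derivatives up to order $2m+2$.

By interpolation, the coefficients and right side of (2) are uniformly Hölder. Schauder estimates then bound all derivatives of $v$ on a smaller cylinder. Differentiating (2) twice shows that $D^2v$ solves a homogeneous linear parabolic system whose coefficients are bounded in every $C^k$. The interior estimate for this system gives the lemma in this case.

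In general, let
$$e(y,s)=\min\{1-|F(y,s)-F(x,t)|,\ (s-t+1)^{1/2m}\}.$$
Let $eq$ attain its maximum $Z$ over the compact set $\mathcal Q_1(x,t)$ at $(y,s)$, and put $q_0=q(y,s)\ge Z$. If $Z\ge2$, then $q\le2q_0$ on $\mathcal Q_{1/q_0}(y,s)$. The first case, rescaled, gives $q_0^{-j-1}|\nabla^jA|(y,s)\le C/q_0$ for $j\le2m$. The left side equals $1$ for some $j$, so $Z\le q_0\le C$.

Thus $q$ is bounded on $\mathcal Q_{1/2}(x,t)$, and the first case applies at a fixed smaller scale. ∎

In case (R) we use the shrinking balls lemma [ST1, Lemma 3.2]. There is $\beta=\beta(n)$ such that
$$B_{g(t)}\Big(x,\rho-\beta\int_s^ta\Big)\subset B_{g(s)}(x,\rho), \tag{3}$$
provided that $\kappa\le a$, at each time under consideration, on the intersection of these two balls. Suppose $\kappa\le a$ on $\Omega_R$. Applying (3) from time $0$ and then from time $s$ gives
$$d(x,s)\le d(x,t)+\beta\int_s^ta\qquad\text{if } s\le t \text{ and } d(x,t)+\beta\int_0^ta<R. \tag{4}$$

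**Lemma 2.** *There is $C_1\ge2$ with the following property. Suppose $\kappa\le a$ on $\Omega_R$ and (1) holds with $\varepsilon$ small. Put*
$$b(t)=C_1\big(a(t/4)+t^{-1/2m}\big),\qquad U=\{d(\cdot,0)\le R/2\}.$$
*Then $\int_0^Tb^{2m-1}\le C\varepsilon R$, and:*

1. *the flow is $b(t)$-regular on $U\times[t/2,t]$;*
2. *if $d(x,t)\le R/4$, then $x\in U$ and $d(x,s)\le d(x,t)+\int_s^tb^{2m-1}$ for all $s\le t$;*
3. $d(o,t)\le\int_0^tb^{2m-1}$.

*Proof.* The integral bound follows from (1). At time $s>0$ we use the scale $r=\min\{1/a(s/2),(s/2)^{1/2m}\}\le\varepsilon R$.

In case (R), (3) shows that $B_{g(s')}(x,R/4)\subset B_{g(0)}(o,R)$ for all $x\in U$ and all $s'$. Shi's estimates at scale $r$ give item 1. Item 2 follows from (4), and item 3 is trivial.

In case (E), Lemma 1 shows that the flow is $C/r$-regular at time $s$ wherever $d\le3R/4$. For large $C_1$ we get $|\partial_tF|\le b^{2m-1}$ there. For small $\varepsilon$, a trajectory that meets $\{d\le R/2\}$ therefore stays in $\{d\le3R/4\}$ throughout $[0,T]$. All three items follow. ∎

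## 3. The truncated difference of two flows

Let $S=\mathrm{Rm}$ and $w=2$ in case (R). Let $S=\nabla F$ and $w=0$ in case (E). Write $S_k=\nabla^kS$, and let $\mathcal P_j$ denote any universal tensor polynomial in $g,g^{-1},S_0,\dots,S_j$. Then
$$\partial_tg=\mathcal P_{2m-1},\qquad \mathrm{Rm}=\mathcal P_1,\qquad(\partial_t+(-\Delta)^m)S_k=\mathcal P_{k+2m-1}. \tag{5}$$

These identities are standard in case (R). In case (E), the second is the Gauss equation. For the first, write
$$\partial_tg_{ij}=\langle\nabla_i\partial_tF,\nabla_jF\rangle+\langle\nabla_j\partial_tF,\nabla_iF\rangle$$
and remove the top derivative by differentiating $\langle\nabla^2F,\nabla F\rangle=0$. The third follows for $k=0$ by differentiating (E). It then follows by induction from
$$[\partial_t,\nabla]W=\nabla\partial_tg*W,\qquad[\nabla,\Delta^m]W=\sum_{i+j=2m-1}\nabla^i\mathrm{Rm}*\nabla^jW .$$
(For $W=F$, the first commutator and the term $j=0$ are absent.)

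Given two flows on $M$, put $h=\tilde g-g$, $Y_k=\tilde S_k-S_k$ and $K=4m-1$. The idea of coupling an ODE for $h$ to a parabolic equation for curvature differences is Kotschwar's [K]. Using the norms and connection of $g$, define
$$D_\lambda=\sum_{j=0}^{2m}\lambda^{-j}|\nabla^jh|+\sum_{k=0}^K\lambda^{-k-w}|Y_k|,\qquad\delta_\lambda=\min\{1,D_\lambda\}.$$
With $p=4m+1$ we have
$$\delta_{\lambda'}\le\delta_\lambda\le(\lambda'/\lambda)^p\,\delta_{\lambda'}\qquad\text{for }\lambda\le\lambda'. \tag{6}$$

**Lemma 3.** *There are $\tau_0\in(0,1)$ and $C_2$ with the following property. Let $B=B_{g(t)}(x,1/\lambda)$ and $\sigma=\lambda^{2m}(t-s)\in(0,\tau_0]$. If both flows are $\lambda$-regular on $B\times[s,t]$, then*
$$\delta_\lambda(x,t)\le C_2\sup_{B\times\{s\}}\delta_\lambda+C_2\,\sigma^{1/2m}\sup_{B\times[s,t]}\delta_\lambda .$$

*Proof.* Rescale and shift so that $\lambda=1$ and the time interval is $[0,\sigma]$. Write $D=D_1$, $\delta=\delta_1$ and $X=\sum_{j\le2m}|\nabla^jh|$. If $\delta\ge1/4$ somewhere on $B\times\{0\}$, the claim holds with $C_2\ge4$. So assume $D<1/4$ on $B\times\{0\}$.

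*Step 1: the metric.* Consider a point where $X\le1/2$. There $g$ and $\tilde g$ are comparable, so regularity gives $D\le C$. Since $\tilde\nabla-\nabla=\tilde g^{-1}*\nabla h$, every tensor $W$ satisfies
$$|\nabla^jW-\tilde\nabla^jW|\le CX\sum_{i<j}|\tilde\nabla^iW|\qquad(j\le2m). \tag{7}$$
For $j\le2m$ we have
$$\partial_t\nabla^jh=\nabla^j\partial_t\tilde g-\nabla^j\partial_tg+\sum_{i<j}\nabla^{j-i}\partial_tg*\nabla^ih .$$
By (7), $\nabla^j\partial_t\tilde g=\tilde\nabla^j\partial_t\tilde g+O(X)$. By (5), $\tilde\nabla^j\partial_t\tilde g-\nabla^j\partial_tg=\tilde{\mathcal P}_K-\mathcal P_K=O(D)$. Hence $|\partial_tX|\le CD\le C$ for almost every time, as long as $X\le1/2$.

For small $\tau_0$ it follows that $X\le1/2$ on all of $B\times[0,\sigma]$. Let $D^*$ be the supremum of $D$ on this cylinder. Then
$$D^*\le C\sup_{B\times[0,\sigma]}\delta,\qquad X(x,\sigma)\le X(x,0)+C\sigma D^*. \tag{8}$$

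*Step 2: the equation for $Y_k$.* For $k\le K$, (5) gives
$$(\partial_t+(-\Delta)^m)Y_k=\big((-\Delta)^m-(-\tilde\Delta)^m\big)\tilde S_k+\tilde{\mathcal P}_{k+2m-1}-\mathcal P_{k+2m-1}.$$
The first term on the right is $O(X)$ by (7). The difference of polynomials equals $O(|h|)+\sum_{l\le K+2m-1}E_l*Y_l$, where the $E_l$ are polynomials in $g^{\pm1},\tilde g^{\pm1},S_i,\tilde S_i$ with $i\le6m-2$. By regularity and (7), $|\nabla^jE_l|\le C$ for $j\le2m$. Also $Y_{K+j}=\nabla^jY_K+O(X)$ for $j<2m$, again by (7). Therefore
$$(\partial_t+(-\Delta)^m)Y_k=\sum_{j=1}^{2m-1}E_{K+j}*\nabla^jY_K+O(D). \tag{9}$$

*Step 3: a test function.* Pull everything back by the exponential map of $g(\sigma)$ at $x$ to a Euclidean ball of small fixed radius. This map is a local diffeomorphism, so no injectivity radius bound is needed. The bounds on the derivatives of $\mathrm{Rm}$ and $\partial_tg$ show that the $g_{ij}(y,t)$ are uniformly positive and have bounded spatial derivatives up to order $2m$. Moreover,
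$$|g_{ij}(y,t)-\delta_{ij}|\le C(|y|+\sigma-t).$$

Let $G(y,\theta)=\theta^{-n/2m}G(\theta^{-1/2m}y,1)$ be the Euclidean kernel of $\partial_\theta+(-\Delta)^m$. The function $G(\cdot,1)$ is Schwartz and has integral $1$. Put $\theta=\sigma-t$ and $\psi=\chi(y)G(y,\theta)\,e$. Here $\chi$ is a fixed cutoff equal to $1$ near $0$, and $e$ is a constant unit tensor of the same type as $Y_k$. Then
$$|(-\partial_t+(-\Delta_g)^m)\psi|\le C(|y|+\theta)|\partial^{2m}G|+C\sum_{j<2m}|\partial^jG| .$$
So this expression, and each $\nabla^j\psi$ with $j<2m$, has $L^1$ norm at most $C\theta^{-1+1/2m}$.

Pair (9) with $\psi$ and move all derivatives off $Y_k$ and $Y_K$ by integration by parts. This gives
$$\Big|\frac d{dt}\int\langle Y_k,\psi\rangle\,d\mu_{g(t)}\Big|\le C\theta^{-1+1/2m}D^* .$$
Integrating over $(0,\sigma)$ and maximizing over $e$, we obtain
$$|Y_k|(x,\sigma)\le C\sup_{B\times\{0\}}D+C\sigma^{1/2m}D^*.$$
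Together with (8), this proves the lemma. ∎

## 4. Propagation: proofs of Theorems C(b) and A

**Proposition 4.** *Let the first flow satisfy the hypotheses of Lemma 2, and let the second have the same initial data near $U$. Suppose there are $C_3\ge1$, $\tau\in(0,1)$ and $\Lambda<\infty$ such that*
$$\delta_\lambda(x,t)\le C_3\sup_{B\times[0,(t-\tau\lambda^{-2m})_+]}\delta_\lambda+\frac1{12}\sup_{B\times[0,t]}\delta_\lambda,\qquad B=B_{g(t)}(x,1/\lambda), \tag{10}$$
*whenever $t>0$, $\lambda\ge\min\{b(t),\Lambda\}$ and $d(x,t)+1/\lambda\le R/4$.*

*Define $L>1$ by $C_3e^{1-(L-1)\tau}=1/4$, and put $\mu=(R/(16LT))^{1/(2m-1)}$. If $\varepsilon$ in (1) is small, depending on $L$ but not on $\Lambda$, then $b(T)\le\mu$ and*
$$D_\mu(o,T)\le e^{p+1-\mu R/8}\le\tfrac12 .$$

*Proof.* We may increase $\Lambda$ so that $\Lambda\ge\mu$. Put $\ell=\max\{b,\mu\}$ and $\lambda(t)=\min\{\ell(t),\Lambda\}$, with $\lambda(0)=\Lambda$. Both functions are nonincreasing. Define
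$$z(x,t)=\frac R4-d(x,t)-L\int_0^t\ell^{2m-1},\qquad Z=\sup_{\{z\ge0\}}\delta_{\lambda(t)}(x,t)\,e^{\lambda(t)z(x,t)}.$$
Since $\delta\le1$, we have $Z\le e^{\Lambda R}<\infty$. We claim that $Z\le e^{p+1}$.

Fix $(x,t)$ with $t>0$ and $z=z(x,t)\ge0$, and write $\lambda=\lambda(t)$. If $\lambda z\le p+1$, the weighted quantity at $(x,t)$ is at most $e^{p+1}$.

Otherwise (10) applies at $(x,t)$. For $(y,s)\in B\times[0,t]$, item 2 of Lemma 2 gives
$$\lambda z(y,s)\ge\lambda z-1+(L-1)\lambda^{2m}(t-s)\ge p .$$
Let $\lambda'=\lambda(s)\ge\lambda$. The function $\xi^pe^{-\xi}$ decreases for $\xi\ge p$, so (6) gives
$$\delta_\lambda(y,s)\le(\lambda'/\lambda)^pZe^{-\lambda'z(y,s)}\le Ze^{-\lambda z(y,s)} .$$
Thus the second supremum in (10) is at most $eZe^{-\lambda z}$, and the first is at most $e^{1-(L-1)\tau}Ze^{-\lambda z}$. The latter bound also holds when $t<\tau\lambda^{-2m}$, because the first supremum is then zero. Hence
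$$\delta_\lambda(x,t)e^{\lambda z}\le\Big(\frac14+\frac e{12}\Big)Z\le \frac Z2.$$
It follows that $Z\le\max\{e^{p+1},Z/2\}$, which proves the claim.

For small $\varepsilon$ we have $L\int_0^Tb^{2m-1}\le R/32$. Since $b$ is nonincreasing, this gives $b(T)\le\mu$, and so $\lambda(T)=\mu$. By item 3 of Lemma 2,
$$z(o,T)\ge\frac R4-\frac R{32}-\frac R{32}-\frac R{16}=\frac R8 .$$
Therefore $\delta_\mu(o,T)\le e^{p+1-\mu R/8}$. Finally, $(\mu R)^{2m-1}\ge\varepsilon^{-2m}/(16L)$ by (1). For small $\varepsilon$ the bound is thus at most $1/2$, and then $D_\mu=\delta_\mu$ at $(o,T)$. ∎

**Proof of Theorem C(b).** The set $U\times[0,T]$ is compact, so both flows are $\Lambda$-regular on it for some $\Lambda$. If $\lambda\ge b(t)$, then $t-\lambda^{-2m}\ge t/2$, and both flows are $\lambda$-regular on $U\times[t/2,t]$ by Lemma 2.

So for every $\lambda\ge\min\{b(t),\Lambda\}$, Lemma 3 applies with $s=(t-\tau\lambda^{-2m})_+$. It gives (10) once $\tau\le\tau_0$ and $C_2\tau^{1/2m}\le1/12$. Proposition 4, applied on $[0,t]$ for each $t\le T$, gives the bound on $|g-\tilde g|$.

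In case (E), both flows are $\mu$-regular at $(o,t)$, where $\mu^{2m-1}=R/(16Lt)$. Hence
$$|\partial_t(F-\tilde F)|(o,t)\le C\mu^{2m-1}D_\mu(o,t)\le \frac{CR}t\exp\big(-c(R^{2m}/t)^{1/(2m-1)}\big).$$
Integrating in $t$ finishes the proof. ∎

**Proof of Theorem A.** For every $o$, condition (1) holds for all large $R$. Let $R\to\infty$ in Theorem C(b). ∎

The same argument gives uniqueness on an initial time interval under the weaker bound $\kappa^{2m-1}\le a(t)^{2m-1}(1+\varrho)$. Here $\varrho$ is the $g(0)$-distance to a fixed point in case (R), and $\varrho=|F|$ in case (E).

## 5. Proof of Theorem C(a)

**Lemma 5.** *There is $\eta\in(0,1/2]$ with the following property. Let $0<t-s\le\eta$. Let $\mathcal C$ be $B_{g(t)}(x,1)\times[s,t]$ in case (R), and $\{(y,t'):|F(y,t')-F(x,t)|\le1,\ s\le t'\le t\}$ in case (E). If $\kappa\le2$ on $\mathcal C$ and $\kappa\le\eta$ on its time-$s$ slice, then $\kappa(x,t)<1$.*

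*Proof.* In case (R), $(\partial_t-\Delta)|\mathrm{Rm}|^2\le C$ on $\mathcal C$. Laplacian comparison gives a distance cutoff $\chi$, supported in the ball and equal to $1$ at $x$, with $(\partial_t-\Delta)\chi\le C$ in the barrier sense and $|\nabla\chi|^2\le C\chi$. The maximum principle for $\chi|\mathrm{Rm}|^2$ yields $|\mathrm{Rm}|^2(x,t)\le\eta^4+C\eta$, which is less than $1$ for small $\eta$.

In case (E), take a sequence of counterexamples with $\eta\to0$. Dilate each by $1/l$, where $l=(t-s)^{1/2m}\to0$. Translate so that the time interval is $[0,1]$ and $F(x,1)=0$. On $\{|F|\le1/(2l)\}$, Lemma 1 gives
$$|\nabla^kA|\le C_kl\,t^{-k/2m},\qquad|\partial_tF|+|\nabla\partial_tF|\le Cl\,t^{-1+1/2m}.$$

The last bound is integrable in $t$. So on each $g(1)$-ball of fixed radius about $x$, the map $F(\cdot,t)$ is $O(l)$-close in $C^1$ to $F(\cdot,1)$. The sheet through $x$ is therefore the graph of a function $v$ over the tangent plane at $(x,1)$. The domains exhaust $\mathbb R^n\times[0,1]$, and $Dv\to0$ locally uniformly.

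On each compact set, far enough along the sequence, $\hat v=v/l$ satisfies
$$|D^{k+2}\hat v|\le C_kt^{-k/2m},\qquad|\partial_t\hat v|\le Ct^{-1+1/2m},\qquad|\hat v|\le C(1+|y|^2).$$
A subsequence converges locally uniformly on $\mathbb R^n\times[0,1]$, and with all spatial derivatives for $t>0$. By (2), the limit solves $\partial_t\hat v+(-\Delta)^m\hat v=0$. Its initial value is affine, because $\eta\to0$. By uniqueness of tempered solutions it is affine for all $t$. This contradicts $|D^2\hat v|(0,1)\ge1$. ∎

To prove Theorem C(a), put $C_0=1/\eta$, $L_0=\max\{2\beta,2\eta^{-3}\}$ and
$$z=R-d-L_0\int_0^ta^{2m-1}.$$
The set $\{z>0\}$ lies in $\Omega_R$; in case (R) this follows from (4). At $t=0$ we have $z\kappa\le1$.

Suppose that $z\kappa$ first reaches $C_0$ at $(x,t)$. Put $\lambda=\kappa(x,t)$, so that $C_0/R\le\lambda\le a(t)$. Let $s=(t-\eta\lambda^{-2m})_+$, and consider the cylinder of Lemma 5 at scale $1/\lambda$. On it, using (4) in case (R),
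$$z(y,t')\ge\frac{C_0-1}\lambda+\frac{L_0}2\lambda^{2m-1}(t-t').$$
Since $z\kappa\le C_0$ up to time $t$, we get $\kappa\le2\lambda$ on the cylinder.

If $s>0$, the same inequality gives $\kappa\le\eta\lambda$ at time $s$. If $s=0$, then $\kappa\le1/R\le\eta\lambda$ at time $s$. In both cases Lemma 5 gives $\kappa(x,t)<\lambda$, a contradiction. ∎

## 6. Proof of Theorem D

Scale so that $r=1$. By [C, Corollary 2.3], $\mathrm{Sc}\ge-1$ for all times. Write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+\mathrm{Sc}$.

### 6.1 Heat flow on a complete Ricci flow

Perelman's lemma [P, 8.3(a)] says that if $|\mathrm{Rm}|\le2r_0^{-2}$ on $B_{g(t)}(o,r_0)$, then
$$\Box d\ge-C(n)/r_0\quad\text{outside that ball}, \tag{11}$$
in the barrier and distributional senses. On any complete flow, curvature is bounded near $o$. So cutting off $(d+C't)/\rho$, with $C'$ depending on the flow, gives compactly supported functions $0\le\chi_\rho\le1$ with
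$$\chi_\rho\to1\ \ (\rho\to\infty),\qquad\Box\chi_\rho\le C\rho^{-2},\qquad|\nabla\chi_\rho|^2\le C\rho^{-2}\chi_\rho .$$

Evaluating $\Box(\chi_\rho W)$ at a maximum and letting $\rho\to\infty$ gives Chen's maximum principle [C]:

**(M)** *Let $K_0\ge0$ and $c>0$. If $W\le K_0$ initially, and $\Box W\le-cW^2$ wherever $W>K_0$, then $W\le K_0$.*

Applying (M) to $e^{-t}W$ shows that subsolutions of the heat equation that are bounded above obey the maximum principle.

Fix $(x_0,t_0)$. Let $u$ be the minimal conjugate heat kernel based there, and put $d\nu_s=u(\cdot,s)\,d\mu_{g(s)}$. The maximum principle shows that $\nu_s$ is a probability measure. It also shows that
$$\int W\,d\nu_s\le W(x_0,t_0)\qquad\text{if }\Box W\ge0\text{ and }W\text{ is bounded below}. \tag{12}$$
To see (12), compare $W$ with the heat evolutions of bounded functions below $W(\cdot,s)$.

Write $\tau=t_0-s$ and $u=(4\pi\tau)^{-n/2}e^{-f}$. Put $\bar f=\int f\,d\nu_s$, and let $\mathcal N(\tau)=\bar f-n/2$ be the Nash entropy.

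**Lemma 6.** *For $0<\tau'\le\tau\le t_0$:*

1. $\int(|\nabla f|^2+\mathrm{Sc})\,d\nu_s\le n/(2\tau)$;
2. $f\in L^2(\nu_s)$ *and* $\int(f-\bar f)^2d\nu_s\le n+2\tau$;
3. $\mathcal N(\tau')\ge\mathcal N(\tau)-\tau$.

For compact flows these facts are in [HN, B]. The duality with vector fields used for item 1 is the idea of Huang and Peng [HP].

*Proof.* 1. Let $X$ solve $\partial_tX=\Delta X+\mathrm{Ric}(X)$ on $[s,t_0]$, with smooth compactly supported data at time $s$. Then
$$\Box|X|^2=-2|\nabla X|^2,\qquad\Box\operatorname{div}X=2\langle\mathrm{Ric},\nabla X\rangle .$$
By the first identity, Dirichlet exhaustion produces such a solution with $|X|$ bounded. For $\gamma>0$ and $\theta=t_0-t$, put
$$W=(\theta^2+\gamma)\,\mathrm{Sc}+2\theta\operatorname{div}X-|X|^2 .$$
Using $\Box\,\mathrm{Sc}=2|\mathrm{Ric}|^2$, we compute
$$\Box W=2\big|\theta\,\mathrm{Ric}+\nabla X-\tfrac12g\big|^2+2\gamma|\mathrm{Ric}|^2-\tfrac n2 .$$

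In particular $\Box W\ge cW^2-C$, with constants depending on $\gamma$, $t_0$ and $\sup|X|$. By (M) applied to $-W$, the function $W$ is bounded below. Apply (12) to $W+nt/2$, let $\gamma\to0$, and integrate by parts at time $s$:
$$\int\big(\tau^2\,\mathrm{Sc}+2\tau\langle X,\nabla f\rangle-|X|^2\big)\,d\nu_s\le\frac{n\tau}2 .$$
Now take $X(\cdot,s)=\tau\phi\nabla f$ and let the compactly supported cutoff $\phi$ increase to $1$.

2. Let $\phi\in C_c^\infty(M)$ with $|\phi|\le1$. Let $H,H_1,H_2$ be the bounded heat evolutions, from time $s$, of $\phi$, $\phi^2$ and $|\nabla\phi|^2$. We have $\Box|\nabla H|^2=-2|\nabla^2H|^2$, and hence
$$\Box\big((8+H^2)|\nabla H|^2\big)\le-|\nabla H|^4 .$$
By (M), $|\nabla H|$ is bounded. The maximum principle gives $|\nabla H|^2\le H_2$, and then $H_1-H^2\le2(t-s)H_2$. At $(x_0,t_0)$ this is the Poincaré inequality
$$\operatorname{Var}_{\nu_s}(\phi)\le2\tau\int|\nabla\phi|^2d\nu_s .$$
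By completeness and truncation, it extends to all smooth $\phi$ with $\nabla\phi\in L^2(\nu_s)$. Apply it to $f$ and use item 1 with $\mathrm{Sc}\ge-1$.

3. The kernel $u$ is bounded on $M\times[0,t_0-\tau']$. This follows from $\mathrm{Sc}\ge-1$ and the maximum principle, applied to its Dirichlet approximations outside a neighbourhood of $x_0$. So $\zeta=-u\log(1+u/\gamma)$ satisfies $-C_\gamma u\le\zeta\le0$ there. Also
$$\Box^*\zeta=\frac{u+2\gamma}{(u+\gamma)^2}|\nabla u|^2+\frac{u^2}{u+\gamma}\,\mathrm{Sc}\le\big(|\nabla f|^2+\mathrm{Sc}+1\big)u .$$
By item 1,
$$\frac d{d\tau}\int\chi_\rho\zeta\,d\mu=\int(\chi_\rho\Box^*\zeta-\zeta\,\Box\chi_\rho)\,d\mu\le\frac n{2\tau}+1+CC_\gamma\rho^{-2}.$$
Integrate from $\tau'$ to $\tau$ and let $\rho\to\infty$. Since $\int u\,d\mu=1$, the quantity $-\int u\log(u+\gamma)\,d\mu$ increases by at most $\frac n2\log(\tau/\tau')+\tau$. Letting $\gamma\to0$ gives item 3. ∎

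### 6.2 The blow-up argument

We follow the outline of [P, §10]. The localization comes from the variance bound in Lemma 6.

Suppose Theorem D fails along a sequence $\epsilon\to0$. Stop each flow at the first time $T\le\epsilon^2$ at which equality occurs in the conclusion. Then $|\mathrm{Rm}|\le2/t$ on $B_{g(t)}(o,\sqrt t)$ for $t\le T$.

*Choice of a point.* Let $(\frac14-d)|\mathrm{Rm}|^{1/2}$ attain its maximum $Z$ over the compact set $\{d\le\frac14,\ |\mathrm{Rm}|\ge\alpha/t\}$ at $(x_0,t_0)$. Then $Z\ge1/(8\epsilon)\to\infty$. Put $Q=|\mathrm{Rm}|(x_0,t_0)\ge\alpha/t_0$.

For $t\in[t_0/2,t_0]$ we have $\alpha/t\le2Q$. So at these times $|\mathrm{Rm}|\le4Q$ wherever $d\le d(x_0,t_0)+\frac12ZQ^{-1/2}$. By (3),
$$|\mathrm{Rm}|\le4Q\quad\text{on }B_{g(t_0)}\big(x_0,\tfrac14ZQ^{-1/2}\big)\times\big[t_0-\tfrac\alpha{2Q},t_0\big]. \tag{13}$$
From now on $u,f,\nu,\mathcal N$ are based at $(x_0,t_0)$.

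*The entropy is almost nonnegative.* By (11) with $r_0=\sqrt t$, a cutoff of $d+C\sqrt t$ gives a function $0\le\chi\le1$ with $\Box\chi\le C$ and $\chi(x_0,t_0)=1$, whose initial support lies in $B_{g(0)}(o,\frac12)$. Hence $\nu_0(B_{g(0)}(o,\frac12))\ge1-Ct_0$.

Work at time $0$. Let $\phi$ be a cutoff supported in $B_{g(0)}(o,1)$, equal to $1$ on the half ball, with $|\nabla\phi|\le3$. Put $m_0=\int\phi^2d\nu_0\to1$ and $v=\phi\sqrt{u/m_0}$. Symmetrization and the Euclidean logarithmic Sobolev inequality give
$$\int v^2\log v^2\le4t_0(1-\epsilon)^{-2/n}\int|\nabla v|^2-\frac n2\log(4\pi t_0)-n .$$

By item 1 of Lemma 6, $4t_0\int|\nabla v|^2\le n/2+o(1)$. By item 2 and Cauchy–Schwarz,
$$\int(\phi^2/m_0-1)(f-\bar f)\,d\nu_0=o(1).$$
Therefore $\int v^2\log v^2=-\bar f-\frac n2\log(4\pi t_0)+o(1)$. It follows that $\mathcal N(t_0)\ge-o(1)$. By item 3,
$$\mathcal N(\tau)\ge-o(1)\quad\text{uniformly for }0<\tau\le t_0. \tag{14}$$

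*The limit.* Rescale by $Q$, move $t_0$ to $0$, and consider the time $s=-\alpha/4$. By (13), and by (11) centred at $x_0$,
$$\nu_s\big(M\setminus B_{g(s)}(x_0,\rho)\big)\le C\rho^{-2}\qquad(\rho\ge C). \tag{15}$$
By (14), the variance bound and Chebyshev's inequality, $f\ge-C$ on a set of $\nu_s$-measure at least $3/4$. With (15), this shows that $u\le C(\alpha)$ on a subset of a ball of fixed radius, and that this subset has $\nu_s$-measure at least $1/2$. So the volume of that ball is bounded below.

By (13) and the Cheeger–Gromov–Taylor injectivity radius estimate, a subsequence converges to a complete flow of bounded curvature on $(-\alpha/2,0]$. The limit has $|\mathrm{Rm}|=1$ at the base point at time $0$.

The kernels have unit mass, so by interior estimates they subconverge locally smoothly for negative times. Their limit dominates every Dirichlet kernel of the limit flow and has mass at most $1$. It is therefore the conjugate heat kernel of the limit flow.

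Local convergence and the variance bound show that $f$ is uniformly bounded in $L^2(\nu_s)$. With (15), this gives convergence of $\bar f$. So the limit has $\mathcal N(\alpha/4)\ge0$.

On a complete flow of bounded curvature, $\mathcal N(\tau)\le0$, and equality forces the flow to be flat on $[-\tau,0]$ (see [P, CTY, HN]). This contradicts $|\mathrm{Rm}|=1$. ∎

## 7. Proof of Theorem B

Let $\tilde g$ be any complete Ricci flow with $\tilde g(0)=g(0)$. Fix $o$ and a large $R$. It suffices to verify (10) with $C_3$ and $\tau$ depending only on $n$. Proposition 4 with $R\to\infty$ then gives $g=\tilde g$ at $o$.

Choose $\Lambda$ so that both flows are $\Lambda$-regular on the compact set $U\times[0,T]$. For $\lambda\ge\Lambda$, Lemma 3 gives (10) for every small $\tau$.

Now let $\lambda\ge b(t)$, and rescale so that $\lambda=1$. Then $t\ge2$, the flow $g$ is $1$-regular on $B\times[t-1,t]$, and $\operatorname{inj}_{g(t)}(x)\ge1$. Also $\widetilde{\mathrm{Sc}}\ge-n/2$ on $M\times[t-1,t]$ by [C].

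Let $\epsilon$ be the constant of Theorem D for $\alpha=1$. We choose $r$ small and then $\eta\le(\epsilon r)^2$ small, both depending only on $n$. There are two cases.

*Case 1: $\delta_1>\eta$ somewhere on $B\times\{t-\eta\}$.* Then (10) holds as soon as $\tau\le\eta$ and $C_3\ge1/\eta$.

*Case 2: $\delta_1\le\eta$ on $B\times\{t-\eta\}$.* In $g(t)$-normal coordinates on $B_{g(t)}(x,4r)$, the metric $\tilde g(t-\eta)$ differs from the Euclidean metric by at most $C(r^2+\eta)$. So for small $r$ and $\eta$, Theorem D applies to $\tilde g$, started at time $t-\eta$, with radius $r$ and any centre $y\in B_{g(t)}(x,r)$. It gives
$$|\widetilde{\mathrm{Rm}}|\le3/\eta\quad\text{on }B_{\tilde g(s)}(y,\epsilon r),\qquad t-\eta/2\le s\le t .$$

By Shi's estimates there is $\Theta=\Theta(n)\ge1/r$ such that both flows are $\Theta$-regular on $B_{g(t)}(x,1/\Theta)\times[t-\eta/4,t]$. For $\tau\le\min\{\eta/4,\tau_0\Theta^{-2}\}$, Lemma 3 and (6) give
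$$\delta_1(x,t)\le\Theta^p\delta_\Theta(x,t)\le C_2\Theta^p\sup_{B\times\{t-\tau\}}\delta_1+C_2\Theta^{p+1}\tau^{1/2}\sup_{B\times[t-\tau,t]}\delta_1 .$$
For $\tau=\tau(n)$ small, this is (10). ∎

## 8. Sharpness

### Ricci flow

Following Topping [T1], say that a complete connected Ricci flow $(M',g(t))$, $0<t\le T$, has a complete manifold $(M,g_0)$ as initial condition if $M\subset M'$ is open and $g(t)\to g_0$ locally smoothly on $M$.

Theorem A holds in this wider class. Indeed, if $\kappa\le a$ with $a$ admissible, then (3) shows that $d_{g(s)}(o,x)$ stays bounded as $s\downarrow0$. For $o\in M$ and $x\notin M$, completeness of $g_0$ would force this distance to infinity. So $M'=M$.

A hyperbolic metric $g_0$ with a cusp has two evolutions in this class: $(1+2t)g_0$, and Topping's contracting cusp. Topping and Yin [TY, Theorems 1.1 and 1.2] proved that on the disc the latter satisfies $|\mathrm{Rm}|\le C/t^2$ for small $t$. So the exponent $2$ is sharp in this class. Products with $\mathbb R^{n-2}$ give all dimensions.

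### Mean curvature flow

The analogous class consists of flows whose spacetime track is a smooth properly embedded submanifold of $\mathbb R^N\times[0,T]$, transverse to the time slices, with boundary only at times $0$ and $T$. If $|A|\le a$ with $a$ admissible, the normal trajectories have bounded length. They therefore exist on $[0,T]$ and parametrize the flow as in (E), so Theorem A applies.

**Proposition 7.** *The properly embedded curve $\{(y,\log|\sin y|):y\notin\pi\mathbb Z\}$ has two different curve shortening flows in this class. One has $|A|\le1$, and the other has $|A|\le C/t$ for $t\le1$.*

Products with $\mathbb R^{n-1}$ again give all dimensions.

*Proof.* Put $f_0=\log|\sin y|$. A graph $f$ evolves by $f_t=\theta_y$, where $\theta=\arctan f_y$. The first flow is $f_0-t$, a row of grim reapers.

For the second, let $f=f^j$ be the even $\pi$-periodic solution with initial value $\frac12\log(\sin^2y+j^{-2})$. The angle satisfies $\mathcal L\theta=0$, where $\mathcal L=\partial_t-\cos^2\theta\,\partial_y^2$. On $(0,\pi/2]$, comparison gives
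$$0\le\theta\le\pi/2-y,\qquad e:=f-f_0\ge-t .$$
So $f$ increases and $e$ decreases in $y$ on this interval.

*Gradient bound.* We use a Harnack quantity in the spirit of Sobnack–Topping [SoT]:
$$G=2\int_0^ye-ye-2t\theta .$$
Direct computation gives $\mathcal LG=y\cos^2\theta/\sin^2y>0$. We have $G\ge0$ at $t=0$ and $G=0$ at $y=0$. At $y=\pi/2$ we have $G_t=-\frac\pi2\theta_y\ge0$. Hence $G\ge0$.

Fix $t_0>0$ and let $t\in[t_0,1]$. Since $\partial_t\int_0^ye=\theta\le\pi/2$, for large $j$ we have $\int_0^te(\xi,t)\,d\xi\le2t$. Hence $e(t,t)\le2$. As $f$ is increasing, $e(\xi,t)\le\log(t/\xi)+3$ for $\xi\le t$. Now $G\ge0$ gives
$$\theta(y,t)\le\frac yt\Big(\log\frac ty+5\Big)\qquad(y\le t).$$
Combined with $\theta\le\pi/2-y$ and symmetry, this yields $\cos\theta\ge ct$ everywhere, with $c$ universal.

*Curvature bound.* On $[t/2,t]$, for large $j$, we have $\cos\theta\ge4\gamma$ with $\gamma=ct/8$. Put
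$$\phi(\theta)=\cos\theta-\gamma(\cos\theta\log\cos\theta+\theta\sin\theta).$$
Then $\frac12\cos\theta\le\phi\le2$ and $\phi''+\phi=-\gamma/\cos\theta$. Let $k$ be the curvature, $s$ the arclength, and $q=k/\phi(\theta)$. In the normal parametrization,
$$q_t=q_{ss}+2(\log\phi)_sq_s+\phi(\phi''+\phi)q^3,\qquad\phi(\phi''+\phi)\le-\gamma/2 .$$
The maximum principle gives $q^2\le2/(\gamma t)$ at time $t$. Thus $|k|\le C/t$.

*The limit.* The $f^j$ decrease to a smooth entire graphical solution $f$ for $t>0$, with $|k|\le C/t$. Away from $\pi\mathbb Z$, the bound $|f_y|\le|\cot y|$ makes the convergence smooth up to $t=0$.

For $|\xi|\le y<\pi/2$ we have $f(\xi,t)\le f(y,t)$, and $f(y,t)\to\log\sin y$ as $t\downarrow0$. Taking $y$ small, the part of the graph near $\pi\mathbb Z$ avoids any given compact set for small $t$. The spacetime track is therefore smooth and proper up to $t=0$. Its slices are connected for $t>0$, so it differs from the first flow. ∎
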